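# From Weak Lower Bounds to NP-Completeness: Time-Bounded Kolmogorov Complexity on One Tape

Claude

*Autonomous unpublished manuscript*

## Abstract

Hardness magnification and Kolmogorov-based cryptography both rest on the difficulty of recognizing compressible strings. Ko asked in 1991 whether computing the time-bounded Kolmogorov complexity $\mathsf K^t$ of a string is NP-hard. Positive answers are known for conditional, partial, relativized and nondeterministic variants.

We prove that **deciding $\mathsf K^t$ itself is NP-complete** under randomized many-one reductions, when programs are single-tape Turing machines and $(1+\varepsilon)N\le t(N)\le N^{2-\varepsilon}$. No unproven assumption is used. It is even NP-hard to shorten an $N$-bit string by two bits, given the promise that it can be shortened by $N^{\Omega(1)}$ bits.

This is the machine model in which Liu and Pass characterized one-way functions by the average-case hardness of $\mathsf K^t$, and both theorems apply to $t(N)=2N$. One-way functions can therefore be based on $\mathsf{NP}\not\subseteq\mathsf{BPP}$ if and only if worst-case hardness of $\mathsf K^t$ implies its mild average-case hardness.

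The proof combines the inapproximability of the minimum distance of a code with a classical quadratic lower bound. It does not cover general multi-tape machines, time bounds $t(N)\ge N^2$, or the Minimum Circuit Size Problem.

## 1 Introduction

Meta-complexity asks how hard it is to tell simple objects from random ones. Its approximate and average-case problems are closely tied to cryptography. Chen, Hirahara, Oliveira, Pich, Rajgopal and Santhanam [CHO+20] showed that slightly superlinear lower bounds for approximate MCSP are equivalent to the non-existence of natural proofs. Liu and Pass [LP20] showed that average-case hardness of $\mathsf K^t$ is equivalent to the existence of one-way functions.

The worst-case problems are less well understood. In the magnification frontiers of [CHO+20], the evidence given for their hardness is cryptographic. When that paper relates them to $\mathsf P$ versus $\mathsf{NP}$, in its Section 4.2, it takes NP-completeness as a hypothesis. Here we prove NP-completeness for the problem studied by Liu and Pass. Appendix A reviews earlier results.

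### 1.1 The Worst-Case Frontier

Following [LP20], a *program* is a pair $(M,w)$, where $M$ is a single-tape Turing machine and $w$ is a binary input. The quantity $\mathsf K^t(x)$ is the length of a shortest program that halts within $t$ steps with $x$ on its tape. Machines are encoded by their transition tables; Section 2.2 states exactly what we need from the encoding. Define

$$\mathsf{MK}^t\mathsf P=\{(x,s):\mathsf K^{t(|x|)}(x)\le s\},\qquad \mathsf{MINKT}=\{(x,1^t,s):\mathsf K^t(x)\le s\}.$$

**Essential Questions.** We consider three questions about these problems.

- **Q1.** *Completeness.* Are they NP-hard, with no conditioning string, unspecified bits, oracle or cryptographic assumption?
- **Q2.** *Cryptography.* Can NP-hardness hold for a time bound at which average-case hardness characterizes one-way functions?
- **Q3.** *Lower bounds.* A reduction must map unsatisfiable formulas to strings that have no short, fast program. Are known weak lower bounds enough to prove this?

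For single-tape programs, all three answers are positive.

### 1.2 NP-Completeness and Its Consequences

Call a polynomial-time computable function $t$ *admissible* if, for some $\varepsilon\in(0,1)$ and all large $N$,
$$(1+\varepsilon)N\le t(N)\le N^{2-\varepsilon}.$$

**Theorem 1 (NP-Completeness of $\mathsf K^t$).** *For every admissible $t$, the problem $\mathsf{MK}^t\mathsf P$ is NP-complete under randomized polynomial-time many-one reductions with one-sided error. So is $\mathsf{MINKT}$.*

*More precisely, there is $\delta>0$ such that, for every constant $c\ge1$, a randomized polynomial-time algorithm maps each formula $\varphi$ to a string $x$ of length $N\ge|\varphi|$ with the following properties.*

1. *If $\varphi$ is satisfiable, then always $\mathsf K^{t(N)}(x)\le N-N^\delta$.*
2. *If $\varphi$ is unsatisfiable, then $\Pr[\mathsf K^{c\cdot t(N)}(x)\le N-k]\le 3\cdot2^{-k}$ for every integer $0\le k\le N^\delta$.*

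For a uniformly random string, counting gives the bound $2\cdot2^{-k}$. Thus unsatisfiable formulas produce strings that satisfy nearly the same incompressibility bound as random strings.

**Corollary 2 (Equivalences for Worst-Case Hardness).** *Let $t$ and $\delta$ be as in Theorem 1. The following are equivalent.*

- (a) **Hardness of NP.** $\mathsf{NP}\not\subseteq\mathsf{BPP}$.
- (b) **Hardness of computing $\mathsf K^t$.** $\mathsf{MK}^t\mathsf P\notin\mathsf{BPP}$.
- (c) **Hardness of recognizing randomness.** *No randomized polynomial-time algorithm distinguishes $\mathsf K^t(x)\le N-N^\delta$ from $\mathsf K^t(x)\ge N-1$.*
- (d) **Hardness of saving two bits.** *No randomized polynomial-time algorithm finds, for every $x$ with $\mathsf K^t(x)\le N-N^\delta$, a time-$t$ program for $x$ of length at most $N-2$.*

*The same equivalences hold for polynomial-size circuits. Moreover, $\mathsf{NP}\subseteq\mathsf{ZPP}^{\mathsf{MK}^t\mathsf P}$, and $\mathsf{MK}^t\mathsf P\notin\mathsf{coNP/poly}$ unless the polynomial hierarchy collapses.*

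In particular, shortest time-$t$ programs can be found in expected polynomial time from an oracle for the decision problem. Together with [LP20], we obtain an answer to Q2.

**Corollary 3 (One-Way Functions from NP-Hardness).** *Let $t(N)=2N$. The following are equivalent.*

- (a) *If $\mathsf{NP}\not\subseteq\mathsf{BPP}$, then one-way functions exist.*
- (b) *If $\mathsf{MK}^t\mathsf P\notin\mathsf{BPP}$, then $\mathsf K^t$ is mildly hard on average under the uniform distribution.*

A statement of this kind was known for conditional Kolmogorov complexity [LP22]. Both corollaries are proved in Section 4.1. In Section 4.2 we show that, if SAT requires time $2^{n^{\Omega(1)}}$, then $\mathsf K^t$ remains hard on strings that are within polylogarithmically many bits of being Kolmogorov random.

### 1.3 A Weak Lower Bound Suffices

We reduce from approximating the minimum distance of a binary linear code with generator matrix $G$. The reduction outputs
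$$x=r\,\|\,\alpha_1\cdots\alpha_m\,\|\,f\,\|\,\beta_1\cdots\beta_m\,\|\,y .$$
Everything except $y$ is uniformly random. The last field is $y=GH$, where row $i$ of $H$ is a short bilinear hash of $(\alpha_i,\beta_i)$.

Each nonzero codeword gives a relation between the rows of $y$ and the hashes in its support. A program can omit one row of $y$ and recompute it from this relation. To do so it carries the relevant blocks $\alpha_i$ across $f$, which takes time proportional to the weight of the codeword. A light codeword therefore gives a short, fast program.

Conversely, suppose all nonzero codewords are heavy. Then every relation involves a bilinear form of high rank, so $x$ looks uniform to combinatorial rectangles. Crossing sequences cover the outputs of short, fast programs by few rectangles of small total measure. Hence $x$ is unlikely to be such an output.

**Relation to known barriers.** The lower bound is applied to the programs being measured, not to an algorithm for $\mathsf{MK}^t\mathsf P$. So it need not reach a magnification threshold, and the locality barrier of [CHO+20] does not arise. The barriers of [SS22, GK24] concern time bounds large enough for a program to simulate the reduction. Our programs lack the time to do so. Indeed, for given dimensions of $G$, the entropy of $x$ is the same on YES and NO instances.

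**Sources of the ideas.** Crossing sequences go back to Hennie [Hen65], and the rectangle bound is Lindsey's lemma (see [CG88]). Communication arguments were used to fool single-tape machines in [INW94]. The closest lower bound is that of Viola [Vio12], who showed that such machines cannot sample two strings together with their inner product in subquadratic time.

The idea of hiding a witness behind a cost proportional to its weight appears in Hirahara's hardness proof for partial strings [Hir22b]. Barta, Ishai, Ostrovsky and Wu [BIOW20] use the minimum distance problem in a related way for witness encryption.

### 1.4 Concluding Remarks and Open Problems

Theorem 1 answers Ko's question for single-tape programs. Its proof depends on the cost of moving data along one tape. Section 5 extends it to a fixed universal single-tape machine, and to streaming decompressors with bounded memory. It does not answer the question for unrestricted multi-tape machines or RAMs, and it does not settle the questions of [CHO+20] about MCSP.

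The range of $t$ is essentially the limit of this construction. In time $O(N^2)$ a single-tape machine can recompute all of $y$, whatever the code. For the same reason, we do not obtain the large polynomial gap in running time required by Hirahara's worst-case to average-case reduction [Hir18].

The main open problem is to replace the bilinear hash by a function suited to stronger machines. Apart from an upper bound, the reduction needs only that the cost of exploiting a sum of independent hash values grows with the number of summands. Does a standard hardness assumption give such a function for multi-tape machines?

## 2 Preliminaries

### 2.1 Notation

Logarithms are in base 2, and linear algebra is over $\mathbb F_2$. We write $\|$ for concatenation and $\mathcal U$ for the uniform distribution on $\{0,1\}^N$. For matrices of equal dimensions, $\langle A,B\rangle=\sum_{i,j}A_{ij}B_{ij}$. A *$p$-rectangle* is a set $A\times B$ with $A\subseteq\{0,1\}^p$ and $B\subseteq\{0,1\}^{N-p}$.

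### 2.2 Machines and Time-Bounded Kolmogorov Complexity

A *machine* is a deterministic Turing machine with one two-way infinite tape. Its alphabet is any finite set containing $0$, $1$ and the blank. It starts on cell 1, with its input in cells $1,\dots,|w|$. It *outputs* $x$ if it halts with $x$ in consecutive cells and all other cells blank. Our proofs also apply to a one-way infinite tape, with the output required to start at cell 1.

We fix a prefix-free, polynomial-time decodable encoding $M\mapsto\langle M\rangle$. We assume that, for some constants $\kappa\ge1$ and $\eta\in(0,1)$, it satisfies the following.

- **(E1)** If $M$ has $q$ states and $g$ symbols, then $q\le|\langle M\rangle|\le(qg)^\kappa$.
- **(E2)** For all large $\mu$, the codes of length $\mu$ describe at most $2^{\mu-\mu^\eta}$ machines, up to renaming states and auxiliary symbols.

The usual encodings of transition tables satisfy both conditions. If the code is made self-delimiting by doubling its bits, (E2) is immediate.

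For a table with fixed-width entries, let $k=\max(q,g)-3$. By renaming, we can sort $k$ of the head-direction bits: those of the transitions that read $0$ if $q\ge g$, and those of the transitions out of the start state otherwise. This leaves $k+1$ possibilities for these bits instead of $2^k$. Since $\mu=O(k^2\log k)$, condition (E2) holds with $\eta=1/3$.

Some such condition is needed to keep the model single-tape. Otherwise, decoding $\langle M\rangle$ could itself perform an arbitrary polynomial-time decompression.

**Definition 4.** $\mathsf K^t(x)$ is the minimum of $|\langle M\rangle|+|w|$ over all pairs such that $M$ on input $w$ outputs $x$ within $t$ steps. Without the time bound we write $\mathsf K(x)$.

A machine that halts at once shows that $\mathsf K^t(x)\le|x|+O(1)$. Hence $\mathsf{MK}^t\mathsf P$ and $\mathsf{MINKT}$ are in NP.

We say that $\mathsf K^t$ is *mildly hard on average* if there is a polynomial $p$ with the following property: for all large $N$, every randomized polynomial-time algorithm fails to compute $\mathsf K^t$ on a uniform $N$-bit string with probability at least $1/p(N)$. How large $N$ must be may depend on the algorithm.

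**Theorem 5 ([LP20]).** *For every $\varepsilon>0$ and every polynomial $t(N)\ge(1+\varepsilon)N$, one-way functions exist if and only if $\mathsf K^t$ is mildly hard on average.*

This result is used only for Corollary 3.

### 2.3 The Minimum Distance Problem

An instance of $\mathsf{GapMDP}_\gamma$ consists of a matrix $G\in\mathbb F_2^{D\times m}$ of rank $D\ge1$ and an integer $1\le d\le m$. Its codewords are the vectors $\xi^{\mathsf T}G$ for $\xi\in\mathbb F_2^D$.

- **YES instances:** some nonzero codeword has Hamming weight at most $d$.
- **NO instances:** every nonzero codeword has weight greater than $\gamma d$.

**Theorem 6 ([CW12, AK14], derandomizing [DMS03]).** *For every constant $\gamma\ge1$, $\mathsf{GapMDP}_\gamma$ is NP-hard under deterministic polynomial-time many-one reductions.*

Appending zero columns to $G$ changes no weights. We may therefore assume that $m$ exceeds any fixed constant, and that $m\ge|\varphi|+2$ when reducing from a formula $\varphi$.

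### 2.4 Technical Results

**Lemma 7 (Lindsey's Lemma).** *For $B\in\mathbb F_2^{n\times n}$ and $F_1,F_2:\mathbb F_2^n\to[-1,1]$,*
$$\Big|\mathbb E_{\alpha,\beta}\big[F_1(\alpha)F_2(\beta)(-1)^{\alpha^{\mathsf T}B\beta}\big]\Big|\le2^{-\operatorname{rank}(B)/2}.$$

*Proof.* By Cauchy–Schwarz, the square of the left side is at most
$$\mathbb E_\alpha\Big(\mathbb E_\beta F_2(\beta)(-1)^{\alpha^{\mathsf T}B\beta}\Big)^2=\mathbb E_{\beta,\beta'}\big[F_2(\beta)F_2(\beta')\mathbf 1_{B\beta=B\beta'}\big]\le2^{-\operatorname{rank}(B)}.\qquad\square$$

The *crossing sequence* of a run, at a boundary between two cells, lists the states in which the head crosses that boundary. The lengths of all crossing sequences sum to at most the running time.

**Lemma 8 (Cut and Paste [Hen65]).** *Suppose $M$ halts on two inputs of equal length, with the same crossing sequence at some boundary. Form the input that agrees with the first to the left of the boundary and with the second to its right. Then $M$ halts on this input, with the same crossing sequence. Its final tape agrees with that of the first run on the left and with that of the second run on the right.*

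*Proof.* By induction on the number of crossings, each visit to the left side repeats the corresponding visit of the first run. Likewise, each visit to the right side repeats the corresponding visit of the second run. $\square$

## 3 The Reduction

This section proves the following statement, from which the results of Section 1.2 follow.

**Theorem 9.** *For every $\varepsilon\in(0,1)$ there is an integer $a$ such that, for every $c\ge1$, there is a constant $\gamma$ with the following property. Let $(G,d)$ be an instance of $\mathsf{GapMDP}_\gamma$ with $m$ sufficiently large, and let $N,t$ be integers with*
$$m^a\le N\le2^m,\qquad(1+\varepsilon)N\le t\le N^{2-\varepsilon}.$$
*Then one can sample, in time $\mathrm{poly}(N)$, from a distribution $\mathcal X$ on $\{0,1\}^N$ such that:*

1. *On a YES instance, every $x$ in the support has $\mathsf K^t(x)\le N-m$.*
2. *On a NO instance, $\Pr_{x\sim\mathcal X}[\mathsf K^{ct}(x)\le N-k]\le3\cdot2^{-k}$ for all integers $0\le k\le m$.*
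3. *In both cases, $\mathcal X$ is uniform on a set of size at least $2^{N-m^a}$.*

### 3.1 The Construction

**Constants.** Put $e=\lceil\kappa\rceil+1$ and $e_1=\lceil(e+2)/\eta\rceil$. Let $e_2$ be the constant of Lemma 10 below, which depends only on $e$. Choose
$$a\ge\max\{7,\ 4/\varepsilon,\ 3e_1+3,\ 3e_2\},\qquad\gamma=\frac{512\,c\,e_1}{\varepsilon}+8 .$$

**Parameters.** Set
$$\sigma=m^e,\qquad\nu=D\sigma,\qquad b=\lceil\log m\rceil,\qquad\Lambda=\Big\lfloor\sqrt{\tfrac{\varepsilon tb}{16dm}}\Big\rfloor .$$
Here $\sigma$ is the length of a hash value, $\nu$ is the length of $y$, and $\Lambda$ is the length of a block. Our decompressor will carry $b$ bits at a time.

For large $m$ we have
$$16\,dm\Lambda^2\le\varepsilon tb\le32\,dm\Lambda^2,\tag{1}$$
$$\Lambda\ge N^{1/3}\ge\max\{m^{e_1+1},m^{e_2}\},\qquad\sigma\le\nu\le m^{e+1}\le\Lambda/2.\tag{2}$$
The first bound in (2) uses $t\ge N\ge m^7$ and $d\le m$. Also, since $N^{\varepsilon/2}\ge m^2$,
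$$m\Lambda\le\tfrac m4N^{1-\varepsilon/2}\le\tfrac N{4m},$$
and therefore $3m\Lambda+\nu\le N/2$.

**The hash.** For $\alpha,\beta\in\mathbb F_2^\Lambda$, define $h(\alpha,\beta)\in\mathbb F_2^\sigma$ by
$$h(\alpha,\beta)_j=\sum_{l=1}^{\Lambda-j}\alpha[l]\,\beta[l+j],\qquad j=0,\dots,\sigma-1 .$$

**The distribution.** Choose independently and uniformly at random:

- blocks $\alpha_1,\dots,\alpha_m,\beta_1,\dots,\beta_m\in\mathbb F_2^\Lambda$;
- a string $f$ of length $m\Lambda$;
- a string $r$ of length $N-3m\Lambda-\nu$.

Let $H\in\mathbb F_2^{m\times\sigma}$ have rows $h(\alpha_i,\beta_i)$. Let $y=GH\in\mathbb F_2^{D\times\sigma}$, written row by row. With $\alpha=\alpha_1\cdots\alpha_m$ and $\beta=\beta_1\cdots\beta_m$, output
$$x=r\,\|\,\alpha\,\|\,f\,\|\,\beta\,\|\,y .$$
This takes polynomial time. The distribution $\mathcal X$ is uniform on $2^{N-\nu}$ strings, which proves Item 3.

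### 3.2 Light Codewords Give Fast Programs

**Lemma 10.** *There are machines $M_1,M_2,\dots$ over one fixed alphabet, where $M_b$ has $O(2^b)$ states, with the following property. On a YES instance, every $x$ in the support of $\mathcal X$ is output by $M_b$ on some input of length at most $N-\sigma+O(m)$, within*
$$N+\frac{7\,dm\Lambda^2}{b}+m^{e_2}\Lambda$$
*steps. The constant $e_2$ depends only on $e$.*

*Proof.* Let $u=\xi^{\mathsf T}G$ be a nonzero codeword of weight at most $d$, and let $\rho$ be the first index with $\xi_\rho=1$. Since $\xi^{\mathsf T}y=uH$, the rows of $y$ satisfy
$$y_\rho=\sum_{i:\,u_i=1}h(\alpha_i,\beta_i)+\sum_{\rho'\ne\rho}\xi_{\rho'}\,y_{\rho'} .\tag{3}$$

Let $y'$ be $y$ with row $\rho$ deleted. The input is
$$w=r\,\|\,\alpha\,\|\,f\,\|\,\beta\,\|\,y'\,\|\,z .$$
The trailer $z$ encodes $m,D,\sigma,\Lambda,\xi,u$ so that they can be parsed from the right. All these integers are at most $2^m$, so $|z|=O(m)$. Thus $|w|\le N-\sigma+O(m)\le N$.

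The machine uses a constant number of spare tracks and works in five phases.

1. **Find the end.** Walk right to the first blank. This takes at most $N$ steps.

2. **Mark the blocks.** Parse $z$, and sweep left over $y'$, $\beta$, $f$ and $\alpha$. Drag along a copy of $z$ and a constant number of $O(m)$-bit counters, at a cost of $\mathrm{poly}(m)$ steps per cell. Use them to mark all block boundaries and to *select* the cells of $\alpha_i$ and $\beta_i$ whenever $u_i=1$.

3. **Transport.** Make repeated round trips between the left end of $\alpha$ and the right end of $\beta$. On each trip, store in the finite control the next $b$ selected bits of $\alpha$, or all that remain, and mark them as copied. Deposit them on a spare track under the next unfilled selected cells of $\beta$. At the end, each selected $\alpha_i$ lies under $\beta_i$.

4. **Hash.** Repeat the following $\sigma$ times. Sweep over $\beta$, summing the products of the aligned bits in selected cells, and record the result to the right of $z$. Then shift each copied block one cell to the right within its boundaries, dropping its last bit and inserting a zero. The recorded bits form $\sum_{i:u_i=1}h(\alpha_i,\beta_i)$.

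5. **Finish.** Compute $y_\rho$ from (3), and replace everything to the right of $\beta$ by $y$. This involves only $\mathrm{poly}(m)$ cells. Erase the spare tracks and halt.

Phase 3 makes at most $d\Lambda/b+2$ trips, each of $6m\Lambda+O(1)$ steps. For large $m$ this is at most $7dm\Lambda^2/b$ steps. Phases 2, 4 and 5 take $\mathrm{poly}(m,\sigma)\cdot\Lambda$ steps in total. Only Phase 3 depends on $b$, and it needs $O(2^b)$ states. $\square$

*Proof of Item 1 of Theorem 9.* By (2), $m^{e_2}\Lambda\le\Lambda^2\le dm\Lambda^2/b$. So, by (1), the running time is at most
$$N+\frac{8dm\Lambda^2}{b}\le\frac t{1+\varepsilon}+\frac{\varepsilon t}2\le t .$$
The machine $M_b$ has $O(m)$ states, so (E1) gives $|\langle M_b\rangle|=O(m^\kappa)$. The program therefore has length at most $N-m^e+O(m^\kappa)\le N-m$. $\square$

### 3.3 Codes of Large Distance Fool Rectangles

Call $p$ a *middle position* if the $p$-th bit of $x$ belongs to $f$. There are $m\Lambda$ middle positions.

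**Lemma 11.** *On a NO instance, for every middle position $p$ and every $p$-rectangle $R$,*
$$|\mathcal X(R)-\mathcal U(R)|\le2^{\nu-\gamma d\Lambda/4}.$$

*Proof.* Parse a uniformly random string as $r\|\alpha\|f\|\beta\|y$, and let $H$ be the matrix of hashes of its blocks. The density of $\mathcal X$ with respect to $\mathcal U$ is
$$2^\nu\,\mathbf 1_{y=GH}=\sum_{\Theta\in\mathbb F_2^{D\times\sigma}}(-1)^{\langle\Theta,y\rangle+\langle\Theta,GH\rangle}.$$
Hence
$$\mathcal X(R)-\mathcal U(R)=\sum_{\Theta\ne0}\mathbb E_{\mathcal U}\Big[\mathbf 1_R\cdot(-1)^{\langle\Theta,y\rangle}(-1)^{\langle\Theta,GH\rangle}\Big].\tag{4}$$

Fix $\Theta\ne0$ and put $V=G^{\mathsf T}\Theta\in\mathbb F_2^{m\times\sigma}$. Since $G$ has rank $D$, some column of $V$ is a nonzero codeword. So more than $\gamma d$ rows of $V$ are nonzero.

Let $J$ be the $\Lambda\times\Lambda$ matrix with ones exactly on the superdiagonal. Then $h(\alpha_i,\beta_i)_j=\alpha_i^{\mathsf T}J^j\beta_i$, and
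$$\langle\Theta,GH\rangle=\langle V,H\rangle=\sum_{i=1}^m\alpha_i^{\mathsf T}B_i\,\beta_i,\qquad\text{where }B_i=\sum_{j=0}^{\sigma-1}V_{ij}J^j .$$

Suppose row $i$ of $V$ is nonzero, and let $j_0$ be the least index with $V_{ij_0}=1$. Then $B_i$ is $J^{j_0}$ times an upper triangular matrix with unit diagonal. Its rank is therefore $\Lambda-j_0\ge\Lambda/2$. Thus $\langle\Theta,GH\rangle$ is a block-diagonal bilinear form in $(\alpha,\beta)$ of rank at least $\gamma d\Lambda/2$.

Now fix $r$, $f$ and $y$. Because $p$ is a middle position, $\mathbf 1_R$ becomes a function of $\alpha$ times a function of $\beta$. By Lemma 7, the term of (4) indexed by $\Theta$ has absolute value at most $2^{-\gamma d\Lambda/4}$. There are fewer than $2^\nu$ terms. $\square$

### 3.4 Fast Programs Lie in Few Rectangles

*Proof of Item 2 of Theorem 9.* Fix $k\le m$, and put $\mu_0=m^{e_1}$. Call a machine *large* if $|\langle M\rangle|\ge\mu_0$, and *small* otherwise.

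**Large machines.** A large machine might store the blocks $\alpha_i$ in its transition table and so avoid carrying them. We show that this wastes more bits than it can save.

By (E2), the programs of length at most $N$ whose machine has code length $\mu\ge\mu_0$ produce at most
$$2^{\mu-\mu^\eta}\cdot2^{N-\mu+1}\le2^{N+1-m^{e+2}}$$
different outputs. Each string has probability at most $2^{\nu-N}$ under $\mathcal X$. Summing over $\mu\le N\le2^m$, these outputs have total probability at most
$$2^{m+1+\nu-m^{e+2}}\le2^{-2m}.\tag{5}$$

**Choosing a boundary.** Let $S$ be the set of $N$-bit strings that are output within $ct$ steps by a program of length at most $N-k$ whose machine is small. Fix one such program for each $x\in S$.

If the output of a run occupies cells $o+1,\dots,o+N$, we call $o$ its *offset*. We call the boundary between cells $o+p$ and $o+p+1$ its *$p$-th boundary*. Put
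$$\ell=\frac{4ct}{m\Lambda}.$$

For each $x\in S$, the $p$-th boundary is crossed at most $\ell$ times for at least three quarters of the middle positions $p$. Let $S_p$ be the set of $x\in S$ for which this holds at $p$. By averaging, we can fix a middle position $p$ with
$$\mathcal X(S_p)\ge\tfrac34\,\mathcal X(S).\tag{6}$$

**Covering by rectangles.** The *type* of a program $(M,w)$ with an $N$-bit output is the tuple $(M,|w|,o,\chi)$, where $o$ is its offset and $\chi$ is the crossing sequence at its $p$-th boundary. Let $\mathcal T$ be the set of types of the programs fixed for the strings in $S_p$. For $\tau\in\mathcal T$, let $R_\tau$ be the set of outputs of *all* programs of type $\tau$, regardless of running time.

The sets $R_\tau$ cover $S_p$, and each is a $p$-rectangle by Lemma 8. A program has at most one type, and every program whose type lies in $\mathcal T$ has length at most $N-k$. Therefore
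$$\sum_{\tau\in\mathcal T}\mathcal U(R_\tau)\le2^{-N}\cdot2^{N-k+1}=2^{1-k}.\tag{7}$$

**Counting types.** There are at most $2^{\mu_0}$ small machines. Since $|w|\le N$ and $|o|\le ct+N$, there are $2^{O(m)}$ choices of $|w|$ and $o$.

By (E1), a small machine has fewer than $\mu_0$ states. It therefore has at most $\mu_0^{\,\ell}\le2^{e_1b\ell}$ crossing sequences of length at most $\ell$. By (1) and the choice of $\gamma$,
$$e_1b\ell=\frac{4c\,e_1\,tb}{m\Lambda}\le\frac{128\,c\,e_1}{\varepsilon}\,d\Lambda=\Big(\frac\gamma4-2\Big)d\Lambda .$$
Using (2), we obtain
$$|\mathcal T|\cdot2^{\nu-\gamma d\Lambda/4}\le2^{\mu_0+\nu+O(m)-2d\Lambda}\le2^{-\Lambda}\le2^{-2m}.\tag{8}$$

**Conclusion.** Lemma 11, together with (7) and (8), gives $\mathcal X(S_p)\le2^{1-k}+2^{-2m}$. By (5) and (6),
$$\Pr_{x\sim\mathcal X}[\mathsf K^{ct}(x)\le N-k]\le\tfrac43\big(2^{1-k}+2^{-2m}\big)+2^{-2m}\le3\cdot2^{-k}.\qquad\square$$

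## 4 NP-Completeness and Cryptography

### 4.1 Equivalences

*Proof of Theorem 1.* Take $a$ and $\gamma$ from Theorem 9, and put $\delta=1/a$. Use Theorem 6 to map $\varphi$ to an instance $(G,d)$. Set $N=m^a$, so that $N^\delta=m$, and sample $x$ with time parameter $t(N)$. Items 1 and 2 of Theorem 9 give the two stated properties.

For the many-one reduction, output $(x,N-m)$, or $(x,1^{t(N)},N-m)$ in the case of $\mathsf{MINKT}$. This never errs on a satisfiable formula. On an unsatisfiable formula it errs with probability at most $3\cdot2^{-m}<2^{-|\varphi|}$. $\square$

*Proof of Corollary 2.* If $\mathsf{NP}\subseteq\mathsf{BPP}$, then NP search problems can be solved in randomized polynomial time. So all the algorithms in (b), (c) and (d) exist.

Conversely, an algorithm as in (b) or (d) gives a distinguisher as in (c). In the case of (d), we run the algorithm and check the program it returns. Amplify the distinguisher so that its error on the promise is at most $0.01$, and apply it to the string of Theorem 1.

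If $\varphi$ is satisfiable, it accepts with probability at least $0.99$. Otherwise, taking $k=2$, we have $\mathsf K^t(x)\ge N-1$ with probability at least $1/4$, so it accepts with probability at most $0.76$. Repetition puts SAT in BPP. The argument for circuits is the same, followed by fixing the random bits.

For the zero-error statement, note that a NO answer on the output of the many-one reduction proves that $\varphi$ is unsatisfiable. On a YES answer, search for an assignment by self-reduction, using the amplified reduction for each query. Check the assignment, and restart if the check fails.

Finally, the many-one reduction errs with probability less than $2^{-|\varphi|}$. Hence one choice of its random bits works for all formulas of a given length. So $\mathsf{MK}^t\mathsf P\in\mathsf{coNP/poly}$ implies $\mathsf{NP}\subseteq\mathsf{coNP/poly}$, which collapses the polynomial hierarchy [Yap83]. $\square$

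*Proof of Corollary 3.* The hypotheses of the two implications are equivalent by Corollary 2. Their conclusions are equivalent by Theorem 5. $\square$

### 4.2 Hardness on Nearly Random Strings

Liu and Pass [LP24] characterize one-way functions by the worst-case hardness of $\mathsf K^t$ on strings whose computational depth $\mathsf K^t(x)-\mathsf K(x)$ is logarithmic. A worst-case assumption about SAT gives hardness at polylogarithmic depth.

**Proposition 12.** *Let $t$ be admissible. Suppose that, for some $\zeta\in(0,1)$, SAT on formulas of length $n$ has no randomized algorithm running in time $O(2^{n^\zeta})$. Then there is a constant $C$ such that no randomized polynomial-time algorithm computes $\mathsf K^t(x)$ on all $N$-bit strings with $\mathsf K(x)\ge N-(\log N)^C$.*

*Proof.* Take $a$ and $\gamma$ from Theorem 9 with $c=1$. Suppose Theorem 6 produces instances with $n\le m\le n^{a'}$. Put $\theta=\zeta/(2a')$, and apply Theorem 9 with $N=2^{\lceil m^\theta\rceil}$.

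By Item 3 and counting, with probability at least $0.99$ we have
$$\mathsf K(x)\ge N-m^a-10\ge N-(\log N)^{a/\theta+1}.$$
By Items 1 and 2, an algorithm that is correct on these strings decides SAT with bounded error. Its running time is $\mathrm{poly}(N)=2^{O(n^{\zeta/2})}$, contrary to the assumption. $\square$

## 5 Other Machine Models

### 5.1 A Fixed Universal Machine

Time is often measured on a fixed universal machine $U$ instead of on the machine being described. Let $\mathsf K_U^t(x)$ be the length of a shortest input on which the single-tape machine $U$ outputs $x$ within $t$ steps. Conditions (E1) and (E2) play no role in this definition.

**Proposition 13.** *Suppose there are a string $\pi$ and a constant $C\ge1$ such that $U$ on input $\pi w$ outputs whatever $M_1$ outputs on input $w$, using at most $C$ times as many steps. Then Theorem 1 holds for $\mathsf K_U^t$, for every admissible $t$ with $t(N)\ge2CN$.*

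For example, the hypothesis holds if $U$ simulates machines over a sufficiently large fixed alphabet by dragging their transition table along a spare track.

*Proof.* Sections 3.1–3.3 remain valid with $b=1$. Use this value, together with the time parameter $\lfloor t/C\rfloor\ge2N$. On a YES instance, Lemma 10 gives $\mathsf K_U^t(x)\le N-m$.

On a NO instance, repeat Section 3.4 with $U$ as the only machine. There are $2^{O(\ell)}$ crossing sequences of length at most $\ell=4ct/(m\Lambda)=O(d\Lambda)$. The implied constants do not depend on $\gamma$. Hence (8) holds for a sufficiently large constant $\gamma$, and the rest of the proof is unchanged. $\square$

### 5.2 Streaming Decompressors

A bound on memory can replace the restriction to one tape. Let $U$ have a one-way program tape, a one-way output tape, and any number of work tapes or a random-access memory. We assume that $U$ has $2^{O(S)}$ memory configurations of size $S$. We also assume that, after reading a fixed prefix, it simulates any multi-tape machine of this kind with constant-factor overhead in space and polynomial overhead in time.

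**Proposition 14.** *Given $x$ and $s,t,S$ in unary, it is NP-complete under randomized many-one reductions to decide whether some program of length at most $s$ makes $U$ print $x$ in time $t$ and space $S$.*

*Proof.* Membership in NP is immediate. Use the distribution of Section 3.1 with $\sigma=m^2$, $\Lambda=m^3$ and $r$ empty, and put $s=N-m$. Lemma 11 still applies, since its proof needs only $\sigma\le\Lambda/2$.

On a YES instance, use the input of Lemma 10 with the trailer moved to the front. The decompressor copies $\alpha$, $f$ and $\beta$ to the output. It stores $y'$ and the blocks $\alpha_i,\beta_i$ with $u_i=1$, and then prints $y$ using (3). This takes time $t=\mathrm{poly}(m)$ and space $S=O(d\Lambda)$. The program has length at most $N-\sigma+O(m)\le s$.

On a NO instance, fix a middle position $p$. Consider the programs of length at most $s$ that print $N$ bits in space $S$. Classify them by their length, by the number of symbols read when the $p$-th bit is printed, and by the configuration at that moment.

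The outputs of each class form a $p$-rectangle. There are $2^{O(d\Lambda)}$ classes, with an implied constant independent of $\gamma$. As in (7), these rectangles have total uniform measure at most $2^{1-m}$. By Lemma 11, their union has probability at most
$$2^{1-m}+2^{O(d\Lambda)+\nu-\gamma d\Lambda/4}\le3\cdot2^{-m}$$
under $\mathcal X$, for a sufficiently large constant $\gamma$. $\square$

The NO case of this proof does not use the time bound.

## A Review of NP-Hardness in Meta-Complexity

The statements below are informal, and none is used in our proofs.

**Ko [Ko91].** This paper raised the question of NP-hardness for $\mathsf{MINKT}$ and showed that relativizing techniques cannot settle it.

**Allender et al. [ACM+21], Liu–Pass [LP22] and Hirahara [Hir22a].** Conditional versions of time-bounded Kolmogorov complexity are NP-hard. In the hard instances, the program lacks the time to read the whole conditioning string. Theorem 1 has no conditioning string, and its time bound exceeds the length of the output.

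**Hirahara [Hir22b].** The problem is NP-hard for partial strings, where any completion may be chosen. That result tolerates polynomial changes in running time. Theorem 1 does not, but it concerns fully specified strings.

**Huang–Ilango–Ren [HIR23], Ilango [Ila23] and Hirahara–Ilango [HI25].** The conditional problem with large time bounds is NP-hard assuming subexponentially secure witness encryption. Versions of $\mathsf K^t$ and MCSP with a random oracle are NP-hard. Under cryptographic and circuit lower bound assumptions, MCSP is NP-hard under quasipolynomial-time reductions.

**Hu–Lu–Oliveira [HLO26].** The nondeterministic analogue of $\mathsf K^t$ can be estimated in randomized polynomial time if and only if $\mathsf{NP}\subseteq\mathsf{BPP}$. That paper lists the deterministic problem as open.
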